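\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\title{Comparison of Higher Torsion\\ for Arbitrary Local Systems}
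\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an additive, stable invariant of smooth bundles is determined by its values on bundles of linear discs. It follows that the higher torsion constructions of Igusa-Klein and of Dwyer-Weiss-Williams agree for every ring, local system and monodromy, and that they compute the analytic torsion forms of Bismut and Lott for every flat complex vector bundle. This is a Cheeger-M\"uller/Bismut-Zhang theorem for arbitrary families of closed manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

There are three extensions of Reidemeister torsion to a smooth bundle $E\to B$ with a local system $\F$ on $E$. Igusa and Klein use parametrized Morse theory \cite{Ig02}. The smooth torsion of Dwyer, Weiss and Williams \cite{DWW}, in the form given in \cite{BDW}, uses the algebraic K-theory of spaces. Bismut and Lott use the fiber-wise heat kernel \cite{BL}. All three are expected to carry the same information.

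For trivial coefficients, Igusa's axioms \cite{Ig08} show that the two topological invariants are proportional \cite{BDKW}. Ohrt \cite{Oh} showed that they are equal for local systems with finite holonomy, provided $\pi_1B$ acts on the homology of the fiber in such a way that both are defined. On the analytic side, Bismut and Goette \cite{BG} and Goette \cite{Go1} treat bundles with a fiber-wise Morse function. Puchol, Zhang and Zhu \cite{PZZ2} treat unipotent monodromy, either with trivial coefficients, or with finite holonomy, finite $\pi_1B$ and simple fiber. Puchol and Yan \cite{PY} compare analytic torsion with a combinatorial torsion form for unitary $\F$, assuming that a generalized Morse function satisfies Thom-Smale transversality in every fiber.

We remove these hypotheses. Write $Q(E_+)=\Omega^\infty\Sigma^\infty E_+$. A local system of $R$-modules gives a linearization $\lambda:Q(E_+)\to K(R)$ and a map $c(E):B\to K(R)$, $b\mapsto C_*(E_b;\F)$. Each topological construction produces a \emph{lift} of $c(E)$, that is, a map $t:B\to Q(E_+)$ together with a homotopy $\lambda t\simeq c(E)$. The lifts exist for all bundles, and the torsion maps and torsion classes are obtained from them when the monodromy permits. For $R=\C$ we will also extract a topological torsion form $\tau_k(E;\F)$ of degree $2k$, which is always defined.

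\begin{Theorem}\label{main}
Let $E\to B$ be a smooth bundle with compact base and compact fibers.
\begin{itemize}
\item[(a)] For every ring $R$ and every local system $\F$ of finitely generated free $R$-modules on $E$, the Igusa-Klein lift and the smooth lift are homotopic as lifts:
$$\ell^{IK}(E)=\ell^{sm}(E).$$
\item[(b)] Let the fibers be closed, let $\F$ be any flat complex vector bundle on $E$ with antidual $\F^\vee$, and let $k\geq1$. For all choices of metrics and horizontal distribution, the Bismut-Lott form of degree $2k$ in the Chern normalization satisfies, modulo exact forms,
$$\T_k(E;\F^\vee)=-\tau_k(E;\F)+\frac{\zeta'(-k)}2\,\rk\F\int_{E/B}e(T^vE)\,\ch_k(T^vE\otimes\C).$$
\end{itemize}
\end{Theorem}

Here $T^vE$ is the vertical tangent bundle and $\ch_k$ has degree $2k$. Part (a) holds integrally and extends the theorem of \cite{Oh}. Part (b) is the analogue in positive degrees of the theorem of Bismut and Zhang \cite{BZ}. For cohomology classes it gives the formula proposed by Goette \cite[5.5]{Go2}:

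\begin{Corollary}\label{unitary}
Suppose the fibers are closed, $\F$ is unitary, and $\pi_1B$ acts unipotently on $H_*(E_b;\F)$. Then in $H^{2k}(B;\R)$
$$\tau^{IK}_k(E;\F)=\tau_k^{sm}(E;\F)=-\tau^{BL}_k(E;\F)+\frac{\zeta'(-k)}2\rk\F\int_{E/B}e(T^vE)\ch_k(T^vE\otimes\C).$$
\end{Corollary}

As in \cite{Oh}, both topological classes are defined by pulling back the Borel regulator; Remark \ref{classes} gives the conventions. We make no claim about the integral refinement of (b) in differential K-theory conjectured by Bunke and Gepner \cite{BuG}.

Our method is axiomatic, following Igusa \cite{Ig08} and its applications in \cite{BDKW,PZZ2}. We apply the axioms to the \emph{difference} of two torsions, which is defined for all bundles. The main new result is Theorem \ref{vanishing}: an additive, stable invariant that is zero on linear discs is zero everywhere. When the fibers have cells in only one dimension, we deduce this from Waldhausen's manifold approach \cite{Wa82}. The general case follows by killing homotopy groups one at a time, in the spirit of \cite[1.7]{Wa85}. Monodromy obstructs doing so over $B$, but a theorem of Galatius and Randal-Williams \cite{GRW} makes it possible after a change of base that loses no cohomology. The main analytic input for (b) is the gluing formula proved in \cite{PZZ1} and again in \cite{Yan}.

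\textbf{Outline:} Sections \ref{smooth}, \ref{IK} and \ref{BLsec} describe the three torsions and the properties we need. Section \ref{comparison} contains the vanishing theorem and the comparison. The two propositions behind the vanishing theorem are proved in the appendix.

\section{The higher smooth torsion map}\label{smooth}

\subsection{Additive lifts}

Manifolds are smooth and compact and may have boundary. Corners are rounded without comment, and $\partial E$ denotes the fiber-wise boundary. Fix a space $Y$. A \emph{bundle over $Y$} is a smooth bundle $E\to B$ with a map $g:E\to Y$. A \emph{splitting} $E=E_1\cup_{E_0}E_2$ is a decomposition into two subbundles that meet in a possibly empty codimension $0$ subbundle $E_0$ of $\partial E_1$ and of $\partial E_2$. A bundle is \emph{elementary} if it has the form $D(\xi)\to\widetilde B\to B$, where $\widetilde B\to B$ is a finite covering, $D(\xi)$ is the disc bundle of a vector bundle, and $g$ factors through $\widetilde B$.

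Let $\F$ be a local system of finitely generated free $R$-modules on $Y$. The space $Q(Y_+)$ is the group completion of the space of finite sets over $Y$ \cite{Se}, and $S\mapsto\bigoplus_{x\in S}\F_x$ induces the infinite loop map $\lambda:Q(Y_+)\to K(R)$. Its homotopy fiber is the Whitehead space $Wh_\F(Y)$. Lifts through $\lambda$ can be added, and two homotopy classes of lifts of the same map differ by a unique element of $[B,Wh_\F(Y)]$.

For an elementary bundle we have $C_*(E_b;\F)\simeq\bigoplus_{x\in\widetilde B_b}\F_x$, so the finite sets $\widetilde B_b$ give a \emph{tautological lift} of $c(E)$. For a splitting, two cofibration sequences and excision give the \emph{Mayer-Vietoris path}
$$c(E)-c(E_1)\simeq[C_*(E,E_1;\F)]\simeq[C_*(E_2,E_0;\F)]\simeq c(E_2)-c(E_0),$$
where chains are taken fiber-wise.

\begin{Definition}
An \emph{additive lift} assigns to each bundle $E$ over $Y$ a homotopy class $\ell(E)$ of lifts of $c(E)$, such that
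\begin{itemize}
\item[(L1)] $\ell$ is natural for pull-backs and isomorphisms;
\item[(L2)] the Mayer-Vietoris path identifies $\ell(E)-\ell(E_1)$ with $\ell(E_2)-\ell(E_0)$;
\item[(L3)] $\ell(E\times I)=\ell(E)$;
\item[(L4)] $\ell(E)$ is the tautological lift if $E$ is elementary.
\end{itemize}
\end{Definition}

\subsection{The manifold approach}

We recall the model of \cite{Wa82,BDW}; see also \cite[\S2]{Oh}. Let $X$ be a manifold with a map to $Y$. A partition is a codimension $0$ submanifold $M\subset X\times I$ that contains $X\times[0,\frac13]$ and is standard near $\partial X\times I$. Let $\widetilde Q(X)$ be the loop space of Thomason's variant of the $\mathcal S_\bullet$-construction on partitions, stabilized over $X\times I^c$. By construction:
\begin{itemize}
\item an inclusion $M_0\subset M_1$ gives a point $[M_0,M_1]$ of $\widetilde Q(X)$;
\item a chain $M_0\subset M_1\subset M_2$ gives a path $[M_0,M_2]\simeq[M_0,M_1]+[M_1,M_2]$;
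\item if $M_1'=M_0'\cup M_1$ and $M_0=M_0'\cap M_1$, there is a path $[M_0,M_1]\simeq[M_0',M_1']$.
\end{itemize}
Linearization sends $[M_0,M_1]$ to $C_*(M_1,M_0;\F)$, and it sends these paths to those given by cofibration sequences and excision. Configurations of small discs define an infinite loop map $Q(X_+)\to\widetilde Q(X)$ whose composite with linearization is $\lambda$. This map is an equivalence by \cite{Wa82,Wa87}.

Given a bundle $E$ over $Y$, choose $X$ and a fiber-wise embedding $E\subset B\times\operatorname{int}X$ over $Y$. For instance, $X$ can be $E$ with a collar attached. Let $\widehat E$ be a fiber-wise tubular neighborhood and put
$$M(E)_b=X\times[0,\tfrac13]\ \sqcup\ \widehat E_b\times[\tfrac12,\tfrac23].$$
The \emph{smooth lift} $\ell^{sm}(E)$ consists of the transfer $b\mapsto[M(\emptyset),M(E)_b]$, pushed forward to $Q(Y_+)$, and the homotopy given by $C_*(M(E)_b,M(\emptyset);\F)\simeq C_*(E_b;\F)$.

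Codimension $0$ embeddings of $X$, and passage to a disc bundle over $X$, induce maps on $\widetilde Q$ that respect small discs and linearization. Embedding the total space $E$ in $X\times I^c$ relates any choice to the choice $X=E$ by these operations and an isotopy. So $\ell^{sm}(E)$ is well defined.

\begin{Proposition}\label{smadd}
The smooth lift is an additive lift.
\end{Proposition}

\begin{proof}
Properties (L1) and (L4) hold by construction. For (L3), note that a tubular neighborhood of $E\times I$ is also one of $E$. For (L2), which for unipotent bundles is in \cite{BDKW}, enlarge $E_0$ and $E_1$ by a collar of $E_0$ in $E_2$. Then $M(E)=M(E_1)\cup M(E_2)$ and $M(E_0)=M(E_1)\cap M(E_2)$. The chains $M(\emptyset)\subset M(E_1)\subset M(E)$ and $M(\emptyset)\subset M(E_0)\subset M(E_2)$, together with the path $[M(E_0),M(E_2)]\simeq[M(E_1),M(E)]$, give a path whose linearization is the Mayer-Vietoris path.
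\end{proof}

\section{Igusa-Klein Torsion}\label{IK}

\subsection{The Igusa-Klein lift}

Let $\K(Y,\F)$ be the simplicial Waldhausen category of chain complexes filtered by finite graded posets over $Y$. In simplicial degree $q$, an element $x$ of the poset is a $q$-simplex of $Y$ and contributes a copy of $\F_x$ in degree $\deg x$. Weak equivalences are generated by bijections of posets and cancellation of expansion pairs. We use the following results of Igusa; see \cite[Chapters 4, 5]{Ig02}, \cite[\S\S2, 3]{Ig05} and the summary in \cite[\S3]{Oh}.
\begin{itemize}
\item[(I1)] Finite sets in degree $0$ give an equivalence $Q(Y_+)\simeq Kw\K(Y,\F)$. Under it, forgetting the filtration is $\lambda$.
\item[(I2)] Let $f$ be a fiber-wise framed function on $(E,\partial_0E)$. This is a generalized Morse function with framed negative eigenspaces, whose gradient points inward along $\partial_0E\subset\partial E$ and outward along the rest of $\partial E$. It defines a map $B\to|w\K(Y,\F)|$. Over a small simplex $\sigma$ transverse to the bifurcation set, the poset consists of the sheets $x:\sigma\to E$ of critical points, graded by index. Two sheets that meet in a birth-death point are continued by the same ghost point. The complex is naturally quasi-isomorphic to $C_*(E|_\sigma,\partial_0E|_\sigma;\F)$. A regular sublevel set gives a cofibration sequence.
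\item[(I3)] Replacing $f$ by $f+|y|^2$ on $E\times D^j$ does not change this map up to homotopy. For large $j$, framed functions exist and any two are homotopic \cite{Ig87}.
\end{itemize}
With $\partial_0E=\emptyset$ these define the \emph{Igusa-Klein lift} $\ell^{IK}(E)$. No condition on the homology of the fiber is needed at this stage.

\begin{Proposition}\label{IKadd}
The Igusa-Klein lift is an additive lift.
\end{Proposition}

\begin{proof}
Properties (L1) and (L3) follow from (I3). For (L4) use $f(y)=|y|^2$, which has one critical point of index $0$ in each disc. For (L2) choose, after stabilizing, framed functions $f_1$ on $E_1$, $f_0$ on $E_0\times I$ and $f_2$ on $(E_2,E_0)$. Placing $f_2$ above $f_1$ gives a framed function on $E$. Placing it above $f_0$ gives one on $(E_0\times I)\cup E_2\cong E_2$. The two resulting cofibration sequences have the same quotient. Forgetting filtrations turns them into the sequences that define the Mayer-Vietoris path.
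\end{proof}

\subsection{The regulator}

Now let $R=\C$, fix $k\ge1$ and put $N_k=4^k(k!)^2/(2k+1)!$. For a flat bundle $V$ with Hermitian metric $h$, let $\omega(V)$ be $N_k$ times the part of degree $2k+1$ of the odd characteristic form of \cite{BL} for the function $ze^{z^2}$. It is a constant multiple of $\operatorname{Tr}(h^{-1}\nabla h)^{2k+1}$. It is closed and additive under orthogonal sums, it vanishes if $h$ is parallel, and $\omega(V^\vee)=-\omega(V)$. For graded bundles we take alternating sums. All torsion forms of \cite{BL} are likewise taken in degree $2k$ and multiplied by $N_k$.

We regard closed $(2k+1)$-forms and cocycles as maps to $K(\R,2k+1)$. A homotopy class of paths from a form $\alpha$ to a form $\alpha'$ is then a $2k$-form $\beta$ with $d\beta=\alpha'-\alpha$, modulo exact forms. All equations between $2k$-forms are understood modulo exact forms.

We construct the Borel regulator as in \cite{BuG}. The assignment $(V,h)\mapsto\omega(V)$ is a symmetric monoidal map of sheaves on manifolds. Evaluate it on the simplices $\Delta^\bullet$ and realize. Since metrics form a convex set, we get a map of $E_\infty$-spaces $\coprod_nBGL_n(\C)^\delta\to K(\R,2k+1)$. Group completion gives an infinite loop map
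$$r:K(\C)\to K(\R,2k+1)$$
together with natural, additive paths $r[V]\simeq\omega(V)$. If $C$ is a local system of perfect complexes with a metric on its homology $H$, the Postnikov filtration gives a path $[C]\simeq\sum(-1)^i[H_i]$, and hence a path $r[C]\simeq\omega(H)$.

Consider a span $C_1\leftarrow C_0\to C_2$ of such local systems on $B$, with homotopy pushout $C$, and with metrics on the four homology bundles. Applying $r$ to the Mayer-Vietoris path gives a form $\mu$ with
\begin{equation}\label{dmu}
d\mu=\omega(H(C))-\omega(H(C_1))-\omega(H(C_2))+\omega(H(C_0)).
\end{equation}
Let $\mu'$ be the torsion form \cite[\S II]{BL} of the antidual of the long exact homology sequence, with the sign for which it also satisfies \eqref{dmu}. As $k>0$, it vanishes if that sequence is an orthogonal sum of flat Hermitian bundles tensored with constant sequences.

\begin{Lemma}\label{mu}
We have $\mu=\mu'$.
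\end{Lemma}

\begin{proof}
The difference is closed, natural and additive under direct sums. Working over $B\times I$ shows that it is independent of the metrics. Since framed bordism is rationally ordinary homology, it defines a class in $H^{2k}(B\Aut(A);\R)$ for each span $A$ of perfect complexes.

These spans form the bounded derived category of a quiver of type $A_3$. Every object is a sum of indecomposables, which are the shifts of six spans with entries $\C$ or $0$. They can be numbered $J_i$, $i\in\Z$, so that $\Map(J_i,J_j)$ is contractible for $i>j$ and is $\C$ for $i=j$ \cite{Ha}. For $A=\bigoplus J_i^{n_i}$ it follows that $\Aut(A)=G\rtimes L$, where $L=\prod GL_{n_i}(\C)$ and $G$ is unitriangular.

The space $BG$ has a finite $L$-equivariant tower of principal fibrations whose fibers are Eilenberg-MacLane spaces of rational vector spaces. The central element $z=(2^i)_i$ of $L$ acts on these vector spaces by the scalars $2^{j-i}$ with $j>i$. Hence $z-1$ is invertible on $H_q(BG;\Q)$ for $q>0$. As central elements act trivially on group homology, $H_*(L;H_q(BG;\Q))=0$. So $BL\to B\Aut(A)$ is a rational homology isomorphism.

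It therefore suffices to treat $V\otimes J_i$, with $V$ a flat Hermitian bundle and with product metrics. There $\mu'=0$. Since $J_i$ is defined over $\Z$, the form $\mu$ is obtained by applying $r$ to the product of $[V]$ with a loop in $K(\Z)$. As $K_1(\Z)$ is finite, $\mu=0$.
\end{proof}

\subsection{The torsion form}

Let $E\to B$ have fiber dimension $d$. An \emph{Euler datum} consists of a rapidly decreasing Thom form $U$ of $T^vE$, twisted by the orientation bundle, and a vertical vector field $v$ which along $\partial E$ points outward and avoids the support of $U$. It defines a chain map
$$\alpha\mapsto\int_{E/B}\alpha\wedge v^*U .$$
We include the limiting case where $U$ is the current of the zero section and $v$ is transverse to it. The chain map then integrates $\alpha$ over the zero set of $v$, and gives a cochain on transverse simplices of $B$. For closed fibers with a metric connection on $T^vE$, the \emph{standard datum} is the Mathai-Quillen form with $v=0$. Then $v^*U$ is the Euler form $e$. Standard data are compatible with products.

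Any two data extend to a datum over $B\times I$, uniquely up to homotopy. Indeed, outward vector fields form a convex set, and the twisted Thom space has no cohomology below degree $d$. So the two chain maps are related by a canonical homotopy
\begin{equation}\label{gamma}
\alpha\mapsto\pm\int_{E/B}\alpha\wedge\gamma,
\end{equation}
where $\gamma$ has degree $d-1$. If the Thom forms are built locally from a metric connection, $\gamma$ can be built locally from that connection and the two vector fields. This is the Mathai-Quillen term that appears in \cite{BZ}.

Take $Y=E$, choose metrics on $\F$ and on $H=H_*(E_b;\F)$, and put $\alpha=\omega(\F)$. We use simplices in $E$ that are piecewise smooth after reparametrization. The formula
$$\sum_{x}(-1)^{\deg x}\int x^*\alpha,$$
summed over the poset, defines a cocycle on $w\K(E,\F)$. It is strictly additive in cofibration sequences, so it gives an infinite loop map $Q(E_+)\to K(\R,2k+1)$. It equals $\alpha$ on one-point sets. Thus the path $r[\F]\simeq\alpha$ on $E$ extends canonically to a path from $r\lambda$ to this cocycle.

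Pull the cocycle back to $B$ along the map $t$ of a framed function $f$. The ghost contributions cancel in pairs. What remains is the integral of $\alpha$ over the critical manifold, oriented by the parity of the index. This is the chain map of the limiting datum $v=\nabla f$. For any Euler datum we therefore have a sequence of paths
\begin{equation}\label{path}
\omega(H)\ \simeq\ r\,c(E)\ \simeq\ r\lambda t\ \simeq\ \int_{E/B}\omega(\F)\wedge v^*U .
\end{equation}
If $f$ lives on $E\times D^j$, we multiply the given datum by one on $D^j$, which does not change its chain map.

\begin{Definition}
The \emph{topological torsion form} $\tau_k(E;\F)$ is the $2k$-form given by \eqref{path}. In Theorem \ref{main} we use the standard datum and the metric on $H$ dual to the $L^2$-metric on $H^*(E_b;\F^\vee)=H^\vee$.
\end{Definition}

The form is natural and satisfies
\begin{equation}\label{dtau}
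d\tau_k(E;\F)=\int_{E/B}\omega(\F)\wedge v^*U-\omega(H).
\end{equation}
Applying \eqref{dtau} over $B\times I$ to a homotopy of framed functions shows that it is independent of $f$. We drop $\F$ from the notation when it is clear.

Suppose $E$ is cut in two by a subbundle $N$ of closed hypersurfaces. Let $E_0=N\times I$ be a collar and let $E_1,E_2$ be the halves, enlarged so that $E_1\cap E_2=E_0$. Call Euler data on these four bundles \emph{adapted} if they use the same $U$, the fields on $E$ and $E_2$ restrict to those on $E_1$ and $E_0$ respectively, and they agree on $E\setminus E_1$.

\begin{Lemma}\label{tauprops}
\begin{itemize}
\item[(i)] For adapted data, $\tau_k(E)-\tau_k(E_1)-\tau_k(E_2)+\tau_k(E_0)=-\mu$.
\item[(ii)] For closed fibers and product data, $\tau_k(E\times S^2)=2\tau_k(E)$.
\item[(iii)] Let $\xi$ be an oriented vector bundle on $B$, and let $\F$ and its metric be pulled back from $B$. For round fibers, $\tau_k(S(\xi))+\tau_k(S(\xi\oplus\R))=0$.
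\end{itemize}
\end{Lemma}

\begin{proof}
(i) Use the framed functions from the proof of Proposition \ref{IKadd}. Their gradients are adapted, so the terms \eqref{gamma} cancel in the alternating sum. The cofibration sequences give a path between the alternating sum of the maps $t$ and zero. The strictly additive cocycle sends it to a constant path, while $\lambda$ sends it to the Mayer-Vietoris path. This gives (i).

(ii) For a fixed manifold $L$, the form $\tau_k(E\times L)$ does not depend on the datum on $L$, because the corresponding $\gamma$ has degree less than $\dim L$ along $L$. Multiplying by a disc does not change $\tau_k$. Now cut $S^1$ and $S^2$ into hemispheres. In both cases $\mu=0$ by Lemma \ref{mu}. So (i) gives first $\tau_k(E\times S^1)=0$ and then the claim.

(iii) If $\alpha$ is pulled back from $B$, then \eqref{gamma} vanishes because $\deg\gamma<d$. So the Euler datum is irrelevant. By (L4), $\tau_k(D(\xi))=0$. Apply (i) to $S(\xi\oplus\R)=D(\xi)\cup D(\xi)$, where again $\mu=0$.
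\end{proof}

\begin{Remark}\label{classes}
Suppose the metric on $\F$ is parallel. Then $\alpha=0$, so \eqref{path} depends only on the homotopy class of the lift. The resulting null-homotopy of $r\lambda$ transgresses the regulator to a class $b_k\in H^{2k}(Wh_\F(E);\R)$. For a finite holonomy group $G$, this is the only transgression pulled back from $Wh_\F(BG)$, because $BG$ is rationally acyclic. It is therefore the one used in \cite{BDW,Oh}, with the regulator normalized by $\omega$.

If moreover $\pi_1B$ acts unipotently, the Postnikov filtration and a unipotent filtration of $H$ deform $c(E)$ to a constant. Subtracting the value at a base point turns a lift into a torsion map $B\to Wh_\F(E)$. Igusa's mapping cones \cite[4.6]{Ig02} remove the same constant subquotients one after another. The classes $\tau_k^{sm}$ and $\tau_k^{IK}$ are the pull-backs of $b_k$. They are represented by \eqref{path} preceded by the path from $0$ to $\omega(H)$ given by the filtration.

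Igusa also gives an explicit cocycle on the Whitehead space for unitary $\F$. Theorem \ref{main}(a) applies to it as to any other class, but for infinite holonomy we do not compare it with $b_k$.
\end{Remark}

\section{Bismut-Lott Torsion}\label{BLsec}

Let the fibers be closed. Choose a horizontal distribution and metrics on $T^vE$ and $\F$. We need four known properties of the analytic torsion form $\T_k$.
\begin{itemize}
\item[(B1)] It is natural and additive under disjoint unions, and
$$d\T_k(E;\F^\vee)=\omega(H)-\int_{E/B}\omega(\F)\wedge e .$$
This is the transgression formula of \cite[\S III]{BL}, rewritten using $\omega(V^\vee)=-\omega(V)$.
\item[(B2)] Let $E$ be cut along $N$ as above, with all geometric data of product form on the collar. There are forms $\T_k(E_i;\F^\vee)$, each depending only on $E_i$ and its data, such that
$$\T_k(E;\F^\vee)-\T_k(E_1;\F^\vee)-\T_k(E_2;\F^\vee)+\T_k(E_0;\F^\vee)=\mu' .$$
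This is the main theorem of \cite{PZZ1}, valid for any flat bundle; see also \cite{Yan}.
\item[(B3)] For a fiber product with product data \cite[\S III]{BL},
$$\T_k(E\times_BE';\F\otimes\F')=\chi(E'_b)\rk\F'\ \T_k(E;\F)+\chi(E_b)\rk\F\ \T_k(E';\F').$$
\item[(B4)] For an oriented vector bundle $\xi$ with a metric connection, $\T_k(S(\xi);\C)$ is $\zeta'(-k)\ch_k(\xi\otimes\C)$ if the rank is even, and $0$ if it is odd. See \cite{Bu}, and \cite[Theorem 0.1]{PZZ2} for the normalization.
\end{itemize}

\section{A vanishing theorem for additive invariants}\label{comparison}

\subsection{Additive invariants}

\begin{Theorem}\label{vanishing}
Let $Y$ be a space and $\hh$ a generalized cohomology theory. Suppose $\delta$ assigns a class $\delta(E)\in\hh^0(B)$ to every bundle $E\to B$ over $Y$, such that
\begin{itemize}
\item[(A1)] $\delta$ is natural for pull-backs and isomorphisms;
\item[(A2)] $\delta(E)=\delta(E_1)+\delta(E_2)-\delta(E_0)$ for every splitting;
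\item[(A3)] $\delta(E\times I)=\delta(E)$;
\item[(A4)] $\delta$ vanishes on elementary bundles.
\end{itemize}
Then $\delta=0$.
\end{Theorem}

We start with some formal consequences of the axioms. By (A1), $\delta$ depends only on the homotopy class of the map to $Y$. By (A2) and (A3), $\delta(E\times S^i)=\chi(S^i)\delta(E)$. If $B$ is a point then $\delta(E)=0$, by induction on the dimension and on the number of handles. Hence $\delta$ vanishes on \emph{constant} bundles, meaning those pulled back from a point.

Fix a connected manifold $X$ with a map to $Y$, and put $\pi=\pi_1X$. An \emph{$X$-bundle} is a bundle $Z\to B$ with a map $g:Z\to X$ such that $T^vZ$ is stably isomorphic to $g^*TX$. A \emph{section} of it is a fiber-wise map $s:B\times X\to Z$ for which $gs$ is the projection.

Let $\varphi:W\to Z$ be a fiber-wise map of $X$-bundles over $X$. After multiplying the targets by cubes, $\varphi$ and $Z\to B\times X$ are homotopic to fiber-wise embeddings with trivial normal bundles. Multiplying the sources by cubes as well, we obtain codimension $0$ embeddings $W\subset Z\subset B\times X'$ into the interiors, where $X'=X\times I^c$. Define
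$$\cone(\varphi)=Z\times[0,1]\ \cup\ W\times[1,2]\ \cup\ B\times X'\times[2,3].$$
This is an $X$-bundle with a section, and
\begin{equation}\label{cone}
\delta(\cone(\varphi))=\delta(Z)-\delta(W).
\end{equation}
Write $C(Z)=C_*(X,Z_b;\Z[\pi])$ for the relative chains of the map $Z_b\to X$. Then $C(\cone(\varphi))$ is the mapping cone of $C(W)\to C(Z)$. In particular the \emph{suspension} $\Sigma W=\cone(W\to B\times X)$ shifts $C(W)$ up by one degree, and $\delta(\Sigma W)=-\delta(W)$.

\begin{Definition}
Let $\dim X+2\le n\le n'$. An $X$-bundle $Z$ has \emph{type} $(n,n')$ if every $Z_b\to X$ is $n$-connected and $H^q(X,Z_b;L)=0$ for all $q>n'+1$ and all $\Z[\pi]$-modules $L$.
\end{Definition}

\begin{Proposition}\label{spherical}
If $Z$ has type $(n,n)$, then $\delta(Z)=0$.
\end{Proposition}

\begin{Proposition}\label{resolution}
Let $Z\to B$ have type $(n,n')$ and a section. There are a map of compact manifolds $B'\to B$ that is injective on $\hh^0$, an $X$-bundle $W\to B'$ of type $(n,n)$, and a fiber-wise $n$-connected map $\varphi:W\to Z\times_BB'$ over $X$.
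\end{Proposition}

Both are proved in the appendix.

\begin{proof}[Proof of Theorem \ref{vanishing}]
We first show that $\delta(Z)=0$ if $Z$ has type $(n,n')$ and a section, by induction on $n'-n$. The case $n'=n$ is Proposition \ref{spherical}. For $n'>n$ take $\varphi$ from Proposition \ref{resolution}. The complex $C(W)$ is concentrated in degree $n+1$ up to homotopy, and $H_{n+1}C(W)\to H_{n+1}C(Z)$ is onto. So the mapping cone has no homology below degree $n+2$ and no cohomology above degree $n'+1$. By the theorems of van Kampen and Hurewicz, $\cone(\varphi)$ has type $(n+1,n')$. Thus $\delta$ vanishes on $\cone(\varphi)$ and on $W$. By \eqref{cone}, $\delta(Z)$ pulls back to zero on $B'$, so it is zero.

Now let $p:E\to B$ be any bundle over $Y$. We may assume $B$ and $E$ are connected. Choose a vector bundle $\nu$ on $E$ with $\nu\oplus p^*TB$ trivial, and let $X=D(\nu)$. The zero section makes $E$ an $X$-bundle. The homotopy fibers of $(\Sigma^iE)_b\to X$ are $i$-fold unreduced suspensions, so this map is $(i-1)$-connected. For large $i$, therefore, $\Sigma^iE$ has a section and has type $(i-1,n')$ for some $n'$. Hence $\delta(E)=(-1)^i\delta(\Sigma^iE)=0$.
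\end{proof}

\subsection{Closed fibers}

Let $DE$ be the fiber-wise double, mapped to $Y$ by folding. The passage from closed to compact fibers below follows Igusa \cite[\S5]{Ig08}.

\begin{Corollary}\label{closed}
Let $\delta(E)\in H^j(B;\R)$ be defined for all bundles over $Y$ with closed fibers. Suppose it is natural and additive under disjoint unions, and that
\begin{itemize}
\item[(C1)] $2\delta(E_1\cup E_2)=\delta(DE_1)+\delta(DE_2)$ whenever $\partial E_1=\partial E_2$;
\item[(C2)] $\delta(E\times S^2)=2\delta(E)$;
\item[(C3)] $\delta(S(\xi))+\delta(S(\xi\oplus\R))=0$ if $\xi$ is oriented and the map to $Y$ factors through $B$.
\end{itemize}
Then $\delta=0$.
\end{Corollary}

\begin{proof}
Extend $\delta$ to all bundles by $\delta(E)=\frac12(\delta(DE)+\delta(\partial E))$. Given a splitting, write $\partial E_i=E_0\cup A_i$, so that $\partial E=A_1\cup A_2$. Put $G_i=E_i\cup_{A_i}E_i$. Then $DE_i=G_i\cup(E_0\times I)$ and $DE=G_1\cup G_2$. Applying (C1) to these six unions gives
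\begin{align*}
\delta(\partial E_1)+\delta(\partial E_2)-\delta(\partial E)&=\delta(DE_0)=\delta(\partial(E_0\times I)),\\
\delta(DE_1)+\delta(DE_2)-\delta(DE)&=\delta(D(E_0\times I)).
\end{align*}
Hence
\begin{equation}\label{almost}
\delta(E)=\delta(E_1)+\delta(E_2)-\delta(E_0\times I).
\end{equation}
Let $N$ have closed fibers. Cut $S^1$ into four arcs and group opposite arcs together. Then (C1) gives $\delta(N\times S^1)=2\delta(N\times S^1)$, so this class is zero. With (C2) we get $\delta(N\times I)=\delta(N\times I^2)=\delta(N)$. Now \eqref{almost} for $DE\times I=(E\times I)\cup_{\partial E\times I}(E\times I)$ reads
$$\delta(DE)=2\delta(E\times I)-\delta(\partial E).$$
This is (A3), and then \eqref{almost} is (A2).

For (A4), pass to a finite covering of $B$ over which $\widetilde B$ is trivial and $\xi$ is oriented. This is injective on real cohomology, and there (A4) is (C3). So Theorem \ref{vanishing} applies.
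\end{proof}

\subsection{Comparing the torsions}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Take $Y$ to be the total space of the given bundle. For every bundle $E'\to B'$ over $Y$ put
$$\delta(E')=\ell^{sm}(E')-\ell^{IK}(E')\in[B',Wh_\F(Y)].$$
The Whitehead space is an infinite loop space, and $\delta$ satisfies (A1)--(A4) by Propositions \ref{smadd} and \ref{IKadd}. So $\delta=0$. Apply this to $E'=E$ with the identity map to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Take $Y=BGL_n(\C)^\delta$ with $n=\rk\F$. Put $J(\xi)=\frac12\zeta'(-k)\ch_k(\xi\otimes\C)$ and
$$\delta(E)=\T_k(E;\F^\vee)+\tau_k(E;\F)-n\int_{E/B}e(T^vE)\,J(T^vE).$$
This form is closed by (B1) and \eqref{dtau}. It is natural, so working over $B\times I$ shows that its class does not depend on the geometric data. It is additive under disjoint unions. We check the conditions of Corollary \ref{closed}.

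(C1) Choose geometric data on $E_1$ and $E_2$ that have the same product form near their common boundary. For $A,A'\in\{E_1,E_2\}$ consider $A\cup A'$. Compute $\T_k$ by (B2), and compute $\tau_k$ for adapted data by Lemma \ref{tauprops}(i). The terms $\mu'$ and $-\mu$ cancel by Lemma \ref{mu}. The change \eqref{gamma} from the adapted to the standard datum is the fiber integral of a local expression, and so is the last term of $\delta$. Hence $\delta(A\cup A')=a(A)+a'(A')$, where each of the forms $a,a'$ depends only on its argument. Therefore
$$\delta(E_1\cup E_2)+\delta(E_2\cup E_1)=\delta(DE_1)+\delta(DE_2).$$

(C2) Multiplication by $S^2$ doubles each of the three terms: the first by (B3), the second by Lemma \ref{tauprops}(ii), and the third because $TS^2$ is stably trivial.

(C3) Add the values on $S(\xi)$ and $S(\xi\oplus\R)$. By (B3) with $E'=B$ and by (B4), the first terms add up to $2nJ(\xi)$. The second terms add up to zero by Lemma \ref{tauprops}(iii). Both vertical tangent bundles are stably the pull-back of $\xi$, and the Euler characteristics of the two fibers add up to $2$. So the third terms add up to $-2nJ(\xi)$.

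Thus $\delta=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unitary}]
The first equality follows from part (a) and Remark \ref{classes}. We have $\F^\vee\cong\F$. The class $\tau_k^{BL}$ is defined in \cite{PZZ2} by adding to $\T_k$ the torsion form of a unipotent filtration of $H^\vee$. By Lemma \ref{mu} with $C_2=0$, this correction is the negative of the path from $0$ to $\omega(H)$ in Remark \ref{classes}. So the second equality follows from part (b).
\end{proof}

\section{Appendix: Proofs of the Two Propositions}

Throughout we may assume that $B$ is connected.

\subsection{Bundles of type $(n,n)$}

Let $\PP^m_q(X\times I^c)$ be the space of partitions of $X\times I^c\times I$ that are isotopic to the bottom collar with $q$ trivial $m$-handles attached. There are three stabilization maps. The first adds a handle. Lower stabilization raises $c$ and replaces $M$ by $M\times I$. Upper stabilization does the same to the complement of $M$. It raises both $c$ and $m$, and replaces $M$ by two copies of $X\times I^{c+2}$ joined by $M\times I$. Let $\PP$ be the homotopy colimit over all three.

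\begin{Theorem}[Waldhausen \cite{Wa82,Wa87}]\label{Wald}
For connected $X$, the plus construction of $\PP$ is equivalent to a component $Q_0(X_+)$ of $Q(X_+)$.
\end{Theorem}

We only use that the two spaces have abstractly isomorphic homology groups.

\begin{Lemma}\label{onP}
We have $\delta(M)=0$ for every family $M\to B$ of partitions in $\PP^m_q(X\times I^c)$.
\end{Lemma}

\begin{proof}
By (A2), (A3) and the vanishing on constant bundles, $(-1)^m\delta(M)$ is unchanged by the stabilizations. Every finite complex is homotopy equivalent to a compact manifold. So we obtain classes $\delta_K\in\hh^0(K)$ for the finite subcomplexes $K\subset\PP$, compatible with restriction.

Let $\tr(M):B\to Q_0(X_+)$ be the Becker-Gottlieb transfer, pushed forward to $X$ and translated to the zero component. It satisfies (A1)--(A3) \cite{BS} and vanishes on constant bundles. So $(-1)^m\tr(M)$ is also unchanged by the stabilizations, and it induces a homomorphism
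$$\Theta:H_*(\PP;\Z)\to H_*(Q_0(X_+);\Z).$$

Let $\Conf$ be the space of unordered configurations of $q$ points in the interior of $I^c$ with labels in the interior of $X$. It has the homotopy type of a finite complex. For $m<c$, attaching a small trivial $m$-handle at each point, with core in the first coordinate directions of $I^c$, defines a map $u:\Conf\to\PP$. The handles form a bundle $E\times D^m$ attached along $E\times S^{m-1}$, where $E$ is elementary over the canonical $q$-fold covering of $\Conf$. Since $1-\chi(S^{m-1})=(-1)^m$, this family has
$$(-1)^m\delta(M)=\delta(E)=0,\qquad(-1)^m\tr(M)=\tr(E).$$
The map $\tr(E)$ is the transfer of the covering, that is, the Barratt-Priddy-Quillen-Segal map $\Conf\to Q_0(X_+)$ \cite{Se}. It is a homology isomorphism in a range of degrees that tends to infinity with $q$ and $c$.

Hence $\Theta$ is onto. By Theorem \ref{Wald}, its source and target are isomorphic finitely generated groups in each degree, so $\Theta$ is an isomorphism. Consequently $u$ is a homology isomorphism in the same range.

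Given $f:B\to\PP$, choose $q$ and $c$ so that this range exceeds $\dim B+1$. Then $\Sigma^\infty u_+$ is $(\dim B+1)$-connected. So there is a stable map $a:\Sigma^\infty B_+\to\Sigma^\infty\Conf_+$ with $ua$ stably homotopic to $f$. The maps and the homotopy are supported on a finite subcomplex $K$ of $\PP$. Therefore $f^*\delta_K=a^*u^*\delta_K=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spherical}]
Put $m=n+1$. After shrinking its upper copy of $X'$ away from $\partial X'$, the suspension $\Sigma Z$ is a family $M$ of partitions of $X'\times I$, and $\delta(M)=-\delta(Z)$. Lower stabilization and adding constant trivial handles do not change $\delta(M)$. By Lemma \ref{onP}, it suffices to show that after these operations one fiber $M_b$ lies in some $\PP^m_q(X')$.

After lower stabilizations, the frontier of $M_b$ has fundamental group $\pi$ and $\dim M_b>2m+3$. The complex $C_*(M_b,X';\Z[\pi])\simeq C(Z)$ is finite and free, with no homology below degree $m$ and no cohomology above it. So it is equivalent to a stably free module in degree $m$, which is $\pi_m(M_b,X')$ by the Hurewicz theorem. After adding handles this module is free. A basis gives a homotopy equivalence from $X'$ with $m$-cells attached to $M_b$. After adding more handles and changing the basis, this equivalence is simple.

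By general position, the basis is represented by disjoint embedded discs attached to a thin bottom collar. Let $M'\subset M_b$ be a regular neighborhood of the collar and the discs. The region between $M'$ and the frontier of $M_b$ is an $s$-cobordism, so $M_b$ is isotopic to $M'$. The inclusion of the collar into $X'\times I$ is a homotopy equivalence. Hence the discs are homotopic in $X'\times I$ to small standard discs, and by general position they are isotopic to them. Thus $M'$ is the collar with trivial $m$-handles attached.
\end{proof}

\subsection{Resolution after a change of base}

Let $\theta$ be a vector bundle of rank $2n$ on a path connected space $S$. A $\theta$-structure on a $2n$-manifold $W$ is a bundle map $TW\to\theta$. Fix a non-empty closed $(2n-1)$-manifold $P$ with a bundle map $\R\oplus TP\to\theta$. Let $\mathcal N^\theta_n(P)$ be the moduli space of $\theta$-manifolds $W$ with boundary $P$ for which $W\to S$ is $n$-connected. It maps tautologically to the space $\Omega_{[\emptyset,P]}B\mathcal C_\theta$ of paths from $\emptyset$ to $P$ in the classifying space of the cobordism category.

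Let $W_{1,1}$ be $S^n\times S^n$ minus an open disc, with the standard framing of \cite[\S2.2]{GRW}. Repeated boundary connected sum with $W_{1,1}$ gives boundary conditions $P=P_0,P_1,\dots$ on the same manifold, and maps between the corresponding spaces.

\begin{Theorem}[{Galatius and Randal-Williams \cite[Theorem 1.5]{GRW}}]\label{GRWthm}
If some $\mathcal N^\theta_n(P_j)$ is non-empty, then
$$\operatorname{hocolim}_j\mathcal N_n^\theta(P_j)\to\operatorname{hocolim}_j\Omega_{[\emptyset,P_j]}B\mathcal C_\theta\simeq\Omega^\infty MT\theta$$
is acyclic.
\end{Theorem}

There is no condition on $\pi_1S$. We will let $S$ run through the fibers of $Z$.

\begin{proof}[Proof of Proposition \ref{resolution}]
Put $a=2n-\dim X$ and $\eta=TX\oplus\R^a$. Let $\theta_b$ be the restriction of $g^*\eta$ to $Z_b$. Let $W_j$ be the boundary connected sum of $X\times I^a$ with $j$ copies of $W_{1,1}$. It has a bundle map to $\eta$ whose underlying map sends these copies to a point of $X$. Through the section $s$, the manifold $W_j$ and its boundary $P_j$ get $\theta_b$-structures that depend continuously on $b$.

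We check that $\mathcal N_n^{\theta_b}(P_j)$ is non-empty for some $j$. The map $s_b:X\to Z_b$ is $(n-1)$-connected. So
$$\ker(\pi_nZ_b\to\pi_nX)\cong\pi_n(Z_b,X)$$
is a finitely generated $\Z[\pi]$-module, say with generators $z_1,\dots,z_j$. On the $i$th copy of $W_{1,1}$, replace the constant map to $Z_b$ by
$$W_{1,1}\to W_{1,1}/\partial\cong S^n\times S^n\to S^n\xrightarrow{z_i}Z_b .$$
Its composite with $g$ is null-homotopic relative to the boundary. So it is covered by a $\theta_b$-structure with the same boundary values as before. The new map $W_j\to Z_b$ is $n$-connected.

As $b$ varies, the two sides of Theorem \ref{GRWthm} form fibrations $\mathcal N\to B$ and $\mathcal O\to B$. The map $\mathcal N\to\mathcal O$ is acyclic on fibers. It is therefore a homology isomorphism, and hence an equivalence of suspension spectra. The manifold $W_0$ with its $\theta_b$-structures is a section of $\mathcal O\to B$. Consequently
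$$\Sigma^\infty\mathcal N_+\to\Sigma^\infty B_+$$
has a section up to homotopy. As $B$ is compact, this section factors through the suspension spectrum of a finite subcomplex of one stage $j$ of $\mathcal N$. Replace that subcomplex by a homotopy equivalent compact manifold $B'$, and make the map $B'\to B$ smooth. It is injective on $\hh^0$.

The map $B'\to\mathcal N$ classifies a smooth bundle $W\to B'$ of $2n$-manifolds with boundary $P_j$, together with a fiber-wise $n$-connected map $\varphi:W\to Z\times_BB'$ and an isomorphism $T^vW\cong\varphi^*g^*\eta$. So $W$ is an $X$-bundle, and each $W_{b'}\to X$ is $n$-connected.

Finally, $P_j\cong\partial(X\times I^a)\to X$ is $n$-connected, because $a>n$. So the pair $(W_{b'},P_j)$ is $(n-1)$-connected. By Poincar\'e duality, $H^q(W_{b'};L)=0$ for $q>n$ and all $L$. Since $\dim X<n$, this gives $H^q(X,W_{b'};L)=0$ for $q>n+1$. Hence $W$ has type $(n,n)$.
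\end{proof}

\begin{thebibliography}{99}
\bibitem{BDKW} B. Badzioch, W. Dorabia{\l}a, J. Klein, B. Williams, \emph{Equivalence of higher torsion invariants}, Adv. Math. 226 (2011).
\bibitem{BDW} B. Badzioch, W. Dorabia{\l}a, B. Williams, \emph{Smooth parametrized torsion: a manifold approach}, Adv. Math. 221 (2009).
\bibitem{BS} J. Becker, R. Schultz, \emph{Axioms for bundle transfers and traces}, Math. Z. 227 (1998).
\bibitem{BG} J.-M. Bismut, S. Goette, \emph{Families torsion and Morse functions}, Ast\'erisque 275 (2001).
\bibitem{BL} J.-M. Bismut, J. Lott, \emph{Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc. 8 (1995).
\bibitem{BZ} J.-M. Bismut, W. Zhang, \emph{An extension of a theorem by Cheeger and M\"uller}, Ast\'erisque 205 (1992).
\bibitem{Bu} U. Bunke, \emph{Equivariant higher analytic torsion and equivariant Euler characteristic}, Amer. J. Math. 122 (2000).
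\bibitem{BuG} U. Bunke, D. Gepner, \emph{Differential function spectra, the differential Becker-Gottlieb transfer, and applications to differential algebraic K-theory}, arXiv:1306.0247.
\bibitem{DWW} W. Dwyer, M. Weiss, B. Williams, \emph{A parametrized index theorem for the algebraic K-theory Euler class}, Acta Math. 190 (2003).
\bibitem{GRW} S. Galatius, O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).
\bibitem{Go1} S. Goette, \emph{Morse theory and higher torsion invariants I, II}, arXiv:math/0111222 and math/0305287.
\bibitem{Go2} S. Goette, \emph{Torsion invariants for families}, Ast\'erisque 328 (2009).
\bibitem{Ha} D. Happel, \emph{Triangulated categories in the representation theory of finite dimensional algebras}, Cambridge Univ. Press, 1988.
\bibitem{Ig87} K. Igusa, \emph{The space of framed functions}, Trans. Amer. Math. Soc. 301 (1987).
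\bibitem{Ig02} K. Igusa, \emph{Higher Franz-Reidemeister torsion}, AMS/IP Stud. Adv. Math. 31, 2002.
\bibitem{Ig05} K. Igusa, \emph{Higher complex torsion and the framing principle}, Mem. Amer. Math. Soc. 177 (2005).
\bibitem{Ig08} K. Igusa, \emph{Axioms for higher torsion invariants of smooth bundles}, J. Topol. 1 (2008).
\bibitem{Oh} C. Ohrt, \emph{Comparison of higher smooth torsion}, arXiv:1901.02481.
\bibitem{PY} M. Puchol, J. Yan, \emph{Generalized Morse functions, excision and higher torsions}, arXiv:2407.17100.
\bibitem{PZZ1} M. Puchol, Y. Zhang, J. Zhu, \emph{Adiabatic limit, Witten deformation and analytic torsion forms}, arXiv:2009.13925.
\bibitem{PZZ2} M. Puchol, Y. Zhang, J. Zhu, \emph{A comparison between the Bismut-Lott torsion and the Igusa-Klein torsion}, arXiv:2105.11985.
\bibitem{Se} G. Segal, \emph{Categories and cohomology theories}, Topology 13 (1974).
\bibitem{Wa82} F. Waldhausen, \emph{Algebraic K-theory of spaces, a manifold approach}, CMS Conf. Proc. 2 (1982).
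\bibitem{Wa85} F. Waldhausen, \emph{Algebraic K-theory of spaces}, Lecture Notes in Math. 1126 (1985).
\bibitem{Wa87} F. Waldhausen, \emph{Algebraic K-theory of spaces, concordance, and stable homotopy theory}, Ann. of Math. Stud. 113 (1987).
\bibitem{Yan} J. Yan, \emph{A new proof of gluing formula for analytic torsion forms}, arXiv:2301.02591.
\end{thebibliography}

\end{document}
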